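\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\def\Cbb{\mathbb{C}} \def\Pbb{\mathbb{P}} \def\Qbb{\mathbb{Q}}
\def\Rbb{\mathbb{R}} \def\Mbb{\mathbb{M}}
\def\Bcal{\mathcal{B}} \def\Fcal{\mathcal{F}} \def\Kcal{\mathcal{K}}
\def\Lcal{\mathcal{L}} \def\Ocal{\mathcal{O}} \def\Pcal{\mathcal{P}}
\def\Scal{\mathcal{S}} \def\Ucal{\mathcal{U}} \def\Vcal{\mathcal{V}}
\def\gfrak{\mathfrak{g}}
\def\grat{\mathfrak{g}_{\mathrm{rat}}}
\def\eps{\varepsilon}
\DeclareMathOperator{\ddc}{dd^c}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}
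\DeclareMathOperator{\Prep}{Prep}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{im}

\begin{document}
\title{Measure rigidity for endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k,d\geq2$. We prove that a general endomorphism $f$ of $\Pbb^k$ of
degree $d$ shares its equilibrium measure only with its own iterates, and
that the same holds for a general regular polynomial endomorphism of
$\Cbb^k$. For an arbitrary $f$, the endomorphisms of a given degree with
equilibrium measure $\mu_f$ are finite in number up to the linear symmetries
of $\mu_f$. For maps without continuous local symmetries, we extend the
Levin--Przytycki theorem to every dimension. The proofs are based on a
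dimension bound for the space of holomorphic vector fields preserving the
Green current near a point of the Julia set.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}

An endomorphism $f$ of $\Pbb^k$ of degree $d\geq2$ has a unique measure of
maximal entropy $\mu_f$, called its \emph{equilibrium measure}. It is the top
power of the \emph{Green current} $T_f$, and its support is the \emph{Julia
set} $J_f$; see~\cite{BD,DS10}. All iterates of $f$ have the same equilibrium
measure. The measure rigidity problem is to find the other maps with this
measure.

In dimension one the problem is well understood. Beardon~\cite{Beardon}
solved it for polynomials. Levin~\cite{Levin} proved that, unless $f$ is
conjugate to a power map, only finitely many rational maps of each degree have
equilibrium measure $\mu_f$. Levin--Przytycki~\cite{LP} expressed equality of
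measures by functional equations between iterates. For a general map the
answer is the simplest possible; see also Ye~\cite{Ye}.

\begin{thm}[Pakovich {\cite{Pak1,Pak2}}]\label{thm:Pakovich}
Let $f$ be a general rational map of degree $d\geq3$. A rational map $g$ of
degree at least $2$ satisfies $\mu_g=\mu_f$ if and only if it is an iterate
of $f$.
\end{thm}

In higher dimensions, Zhang~\cite{Z1} studied the problem for \emph{regular
polynomial endomorphisms}, that is, polynomial self-maps of $\Cbb^k$ that
extend to endomorphisms of $\Pbb^k$. He proved that a general such map $f$
is determined by $\mu_f$ among regular polynomial endomorphisms \emph{of the
same degree}, and he removed the restriction on the degree when $k=2$
\cite[Theorem~1.3]{Z1}. For $k=2$ he also obtained analogues of the theorems
of Levin and Levin--Przytycki. His method uses the stable manifolds of the
hyperplane at infinity, and it compares different degrees by applying the
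one-dimensional theory on the line at infinity. In~\cite{Z2} he proved, by
monodromy arguments, that a general endomorphism of $\Pbb^k$, or a general
regular polynomial endomorphism, commutes only with its iterates. Commutation
implies equality of the measures, but not conversely. For commuting pairs,
see also~\cite{DS02,JSX}; for polynomial automorphisms, see~\cite{Duj}.

In this paper we extend Theorem~\ref{thm:Pakovich} to all dimensions. The
degree of $g$ is unrestricted, and neither map needs to be polynomial.

\subsection{Main results}

Let $\End^k_e$ be the space of endomorphisms of $\Pbb^k$ of degree $e\geq1$,
and put $\End^k:=\bigcup_{e\geq1}\End^k_e$. Let $\Poly^k_d\subset\End^k_d$ be
the space of regular polynomial endomorphisms. For $f\in\Poly^k_d$, write
$f_\Pi$ for the restriction of $f$ to $\Pi:=\Pbb^k\setminus\Cbb^k$.
Throughout, $d\geq2$.

\begin{thm}\label{thm:generic}
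Let $k\geq2$, and let $\Pcal$ be either $\End^k_d$ or $\Poly^k_d$. There is a
Zariski dense open subset $\Ucal\subset\Pcal$, defined over $\Qbb$, with the
following property. For every $f\in\Ucal(\Cbb)$ and every endomorphism $g$ of
$\Pbb^k$ of degree at least $2$,
\[
   \mu_g=\mu_f\quad\Longleftrightarrow\quad g=f^n\ \text{ for some }n\geq1.
\]
Moreover, the identity is the only automorphism of $\Pbb^k$ preserving
$\mu_f$.
\end{thm}

Theorem~\ref{thm:generic} comes from a statement with explicit hypotheses.
Set
\[
   \Gamma_f:=\{\sigma\in\PGL_{k+1}(\Cbb)\mid\sigma_*\mu_f=\mu_f\},
   \qquad
   \Sigma_f^e:=\{g\in\End^k_e\mid\mu_g=\mu_f\}\quad(e\geq2),
\]
and put $\Sigma_f^1:=\Gamma_f$, $\Sigma_f:=\bigcup_{e\geq1}\Sigma_f^e$ and
$\langle f\rangle:=\{f^n\mid n\geq0\}$. To treat both parameter spaces at
once, put $X_f:=\Cbb^k$ if $f\in\Poly^k_d$ and $X_f:=\Pbb^k$ otherwise. Let
$C_f$ be the union of the irreducible components of the critical set
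$\Crit(f)$ that meet $X_f$. A hypersurface $D$ is \emph{preperiodic} if
$f^i(D)=f^j(D)$ for some $i\neq j$.

\begin{thm}\label{thm:explicit}
Let $f\in\End^k_d$, and suppose that $C_f$ is irreducible and not
preperiodic. If $f\in\Poly^k_d$, suppose also that $\Gamma_f$ is finite.
Then $\Gamma_f$ is finite and
\[
   \Sigma_f=\{\sigma\circ f^n\mid\sigma\in\Gamma_f,\ n\geq0\}.
\]
\end{thm}

The next result needs no hypothesis on $f$. It extends Levin's finiteness
theorem to $\Pbb^k$. For regular polynomial endomorphisms of $\Cbb^2$,
compare \cite[Theorem~1.6 and Corollary~3.8]{Z1}.

\begin{thm}\label{thm:finite}
Let $f\in\End^k_d$.
\begin{enumerate}
\item The group $\Gamma_f$ is compact, and every $\Sigma_f^e$ is a finite
union of cosets $\Gamma_f\circ g$.
\item The identity component $\Gamma_f^\circ$ is a torus. There is $m\geq1$
such that $f^m\circ\sigma=\sigma^{d^m}\circ f^m$ for all
$\sigma\in\Gamma_f^\circ$.
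\item If $\Crit(f)$ is irreducible, then $\Gamma_f$ is finite.
\end{enumerate}
\end{thm}

Functional equations require the exclusion of some maps. We call a
holomorphic vector field a \emph{Killing field} if its real local flow
preserves $T_f$. We say that $f$ is \emph{special} if some connected open
set meeting $J_f$ carries a nonzero Killing field. When $k=1$, Levin's
work~\cite{Levin} shows that the special maps are, up to conjugacy, the power,
Chebyshev and Latt\`es maps, so this agrees with the usual terminology.
Write $\Prep(f)$ for the set of preperiodic points of $f$.

\begin{thm}\label{thm:LP}
Let $f\in\End^k_d$ be nonspecial. Then $\Sigma_f=\Fcal\circ\langle f\rangle$
for a finite set $\Fcal$. For every $g\in\End^k$ of degree at least $2$, the
following are equivalent:
\begin{enumerate}
\item $\mu_f=\mu_g$;
\item $f^a\circ g^b=f^{2a}$ and $g^b\circ f^a=g^{2b}$ for some $a,b\geq1$;
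\item the diagonal of $\Pbb^k\times\Pbb^k$ is preperiodic under
$f^a\times g^b$ for some $a,b\geq1$;
\item $\Prep(f)=\Prep(g)$;
\item $f$ and $g$ are not free generators of a semigroup.
\end{enumerate}
The five conditions are also equivalent when $k\geq2$, both maps are regular
polynomial endomorphisms, $f_\Pi$ is nonspecial, and $f$ is not affinely
conjugate to a homogeneous map.
\end{thm}

For $k=2$, the last sentence is \cite[Theorem~1.4]{Z1}. Specialness is an
analytic condition, but it can be ruled out by looking at the critical orbit.

\begin{thm}\label{thm:criterion}
If $f\in\End^k_d$ is special, then $\Gamma_f$ is infinite or some irreducible
component of $C_f$ is preperiodic.
\end{thm}

We do not classify the special maps. For a special map,
Theorem~\ref{thm:finite} describes each $\Sigma_f^e$ but gives no relation
between different degrees.

\subsection{Strategy of the proofs}\label{sect:strategy}

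Equality of the measures implies equality of the Green currents. We
therefore study holomorphic maps that multiply $T=T_f$ by a constant.

\smallskip
\noindent\textit{Step 1: The dimension bound. See Section~\ref{sect:killing}.}
Write $T=\ddc u$ locally. A Killing field imposes a real linear equation
with holomorphic coefficients on the gradient of $u$. If there are too many
such equations, a complex linear one follows. Then $T$ vanishes along a
holomorphic foliation, and $T^k=0$. So the Killing fields near a point of
$J_f$ form a space of bounded dimension. The complexification used here is
modeled on the study of infinitesimal automorphisms of holomorphically
nondegenerate CR manifolds~\cite{Stanton,BER}, but it requires no smoothness
of $u$. A deformation of $g$ inside $\Sigma_f^e$ gives a rational Killing
field, and Theorem~\ref{thm:finite} follows.

\smallskip
\noindent\textit{Step 2: Local symmetries. See Section~\ref{sect:local}.}
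Following Levin~\cite{Levin}, we renormalize a sequence of local symmetries
converging to the identity and obtain a vector field. Related ideas were
applied to commuting maps by Dinh--Sibony~\cite{DS02}. No distortion theorem
is needed, because we stop the renormalization as soon as the displacement
begins to grow. This proves Theorem~\ref{thm:LP}.

\smallskip
\noindent\textit{Step 3: Analytic continuation. See
Section~\ref{sect:continuation}.}
We transport the Killing fields of a ball meeting $J_f$ to other balls by
inverse branches of $f^n$. An integration by parts shows that almost all
branches give the same result. We obtain an invariant local system on a
Zariski open set. Its singular divisor is preperiodic, which leads to
Theorem~\ref{thm:criterion}.

\smallskip
\noindent\textit{Step 4: The critical set. See Section~\ref{sect:generic}.}
Under the hypotheses of Theorem~\ref{thm:explicit}, the functional equations
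force every noninvertible $g\in\Sigma_f$ to ramify along $C_f$ exactly as $f$
does. Hence $g$ factors through $f$. That these hypotheses hold for a general
map rests on the sparsity of postcritically finite maps, proved by
Gauthier--Taflin--Vigny~\cite{GTV}.

\subsection{Applications}

Bell--Huang--Peng--Tucker \cite[Question~5.2]{BHPT} asked for a Tits
alternative for semigroups of endomorphisms in higher dimension. We obtain one
as soon as the semigroup contains a nonspecial map. We also describe the set
$C(f^\infty)$ of all $g\in\End^k$ that commute with some $f^n$, $n\geq1$.

\begin{thm}\label{thm:applications}
Let $f\in\End^k_d$ be nonspecial.
\begin{enumerate}
\item A finitely generated subsemigroup of $\End^k$ containing $f$ has linear
growth or contains a free semigroup of rank two.
\item There are a finite set $\Fcal$ and $N\geq1$ such that
$C(f^\infty)=\Fcal\circ\langle f\rangle$ and every element of $C(f^\infty)$
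commutes with $f^N$.
\end{enumerate}
\end{thm}

For $\Pbb^1$, see~\cite{BHPT,Beaumont2}. For regular polynomial endomorphisms
of $\Cbb^2$, see \cite[Theorems~1.7 and~1.8]{Z1}.

\subsection*{Conventions and organization of the paper}

We often write $fg$ for $f\circ g$. The word \emph{general} refers to a
Zariski dense open subset. Unless stated otherwise, a \emph{ball} is a
Euclidean ball in a holomorphic chart, and $tB$ is the ball concentric with
$B$ whose radius is $t$ times that of $B$.

Section~\ref{sect:basic} collects the background.
Sections~\ref{sect:killing}--\ref{sect:generic} follow the four steps above,
and Section~\ref{sect:applications} proves Theorem~\ref{thm:applications}.

\section{Green currents and inverse branches}\label{sect:basic}

We fix $f\in\End^k_d$ and write $T,\mu,J$ for $T_f,\mu_f,J_f$. Our reference
for this section is~\cite{DS10}.

\subsection{Green currents}

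Let $F:\Cbb^{k+1}\to\Cbb^{k+1}$ be a homogeneous lift of $f$, and let
$G:=\lim d^{-n}\log\|F^n\|$. On $\Cbb^{k+1}\setminus\{0\}$, the function $G$
is continuous and plurisubharmonic, and $\ddc G$ is the pullback of $T$.
Moreover,
\begin{equation}\label{eq:G-bound}
   \bigl|G(z)-\log\|z\|\bigr|\leq M_F,
\end{equation}
where $M_F$ is locally bounded as a function of $F$. If $\omega$ is the
Fubini--Study form of mass one, then
\begin{equation}\label{eq:omega-n}
   \omega_n:=d^{-n}(f^n)^*\omega=T+\ddc u_n,
   \qquad \|u_n\|_\infty=O(d^{-n}),
\end{equation}
with $u_n$ continuous. Among the positive closed $(1,1)$-currents of mass one
with continuous potentials, $T$ is the only solution of $f^*T=dT$. The set $J$
is totally invariant. Neither $T$ nor $\mu$ charges a proper analytic subset
of a connected open set.

Two positive closed $(1,1)$-currents of mass one with continuous potentials
are equal if their $k$-th powers are equal~\cite{BT,Blocki}. Therefore
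\begin{equation}\label{eq:Sigma}
   \Sigma_f^e=\{g\in\End^k_e\mid g^*T=eT\}\qquad(e\geq1).
\end{equation}
In particular, $\Sigma_f$ is a semigroup.

For a ball $U$ and real numbers $0<a\leq b$, let $\Kcal(U;a,b)$ be the set of
holomorphic maps $\sigma:U\to\Pbb^k$ such that $\sigma^*T=cT$ for some
$c\in[a,b]$. The lifting argument in the next lemma is classical;
see~\cite{Ueda}.

\begin{lem}\label{lem:compact}
Each $\Sigma_f^e$ is compact. Each $\Kcal(U;a,b)$ is compact for locally
uniform convergence.
\end{lem}

\begin{proof}
Let $H$ be a lift of $g\in\Sigma_f^e$. Then $G\circ H-eG$ descends to a
pluriharmonic function on $\Pbb^k$, so it is constant. After scaling $H$, we
have $G\circ H=eG$, and \eqref{eq:G-bound} gives
\begin{equation}\label{eq:lift-bound}
   \bigl|\log\|H(z)\|-e\log\|z\|\bigr|\leq(e+1)M_F.
\end{equation}
These normalized lifts form a compact set of maps vanishing only at $0$.

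Write $T=\ddc u$ on $U$, and let $\sigma^*T=cT$. Since $U$ is a ball, $\sigma$
has a holomorphic lift $\hat\sigma:U\to\Cbb^{k+1}\setminus\{0\}$, and
$G\circ\hat\sigma-cu$ is the real part of a holomorphic function $h$.
Replacing $\hat\sigma$ by $\exp(-h)\hat\sigma$, we get $G\circ\hat\sigma=cu$.
By \eqref{eq:G-bound}, these lifts are locally uniformly bounded and bounded
away from $0$. Montel's theorem concludes the proof.
\end{proof}

\subsection{Inverse branches}

An \emph{inverse branch} of $f^n$ on a connected open set $B$ is a holomorphic
map $\phi:B\to\Pbb^k$ with $f^n\phi=\id$. It is injective and satisfies
$\phi^*T=d^{-n}T$. Distinct inverse branches of $f^n$ on $B$ have disjoint
images.

\begin{thm}[Briend--Duval, Dinh--Sibony]\label{thm:branches}
For every $\eps>0$ there is an algebraic hypersurface $Z_\eps\subset\Pbb^k$
such that every $x\notin Z_\eps$ has the following properties.
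\begin{enumerate}
\item The measures $d^{-kn}(f^n)^*\delta_x$ converge to $\mu$.
\item There is a ball $B_x$ centered at $x$ on which, for all large $n$, the
map $f^n$ has at least $(1-\eps)d^{kn}$ inverse branches with images of
diameter $O(d^{-n/2})$.
\end{enumerate}
\end{thm}

This is \cite[Theorem~1.45 and Proposition~1.51]{DS10}; see also~\cite{BD}.
There, (2) is proved at the points where a fixed positive closed current has
small Lelong number. By Siu's theorem, the remaining points lie in a proper
algebraic subset. We use the theorem through the following immediate
consequence.

\begin{cor}\label{cor:branches}
Let $x\notin Z_\eps$, and let $O$ be an open set with $\mu(O)>2\eps$. For all
large $n$, at least $\eps d^{kn}$ of the branches in
Theorem~\ref{thm:branches}(2) send $x$ into $O$.
\end{cor}

\section{Killing fields and finiteness}\label{sect:killing}

\subsection{The dimension bound}

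For a holomorphic vector field $v$, let $\Lcal_v$ denote the Lie derivative
along the real field $v+\bar v$. The Killing fields on an open set $U$ form
the real vector space
\[
   \gfrak(U):=\{v\mid\Lcal_vT=0\text{ on }U\}.
\]
Suppose that $T=\ddc u$. The first derivatives of $u$ are locally integrable,
and $\Lcal_vT=2\ddc\re(vu)$, where $vu=\sum_jv_j\,\partial u/\partial z_j$.
Thus a field $v$ on a ball is Killing if and only if
\begin{equation}\label{eq:killing}
   \re(vu+h)=0\quad\text{almost everywhere}
\end{equation}
for some holomorphic function $h$.

If $\phi$ is a local biholomorphism with $\phi^*T=cT$, $c>0$, we put
$\phi^*v:=(D\phi)^{-1}(v\circ\phi)$. Then
$\Lcal_{\phi^*v}T=c^{-1}\phi^*(\Lcal_vT)$. In particular, $\phi^*$ sends
Killing fields to Killing fields.

Vector fields will arise as follows. Suppose that, in a chart, holomorphic
maps $\tau_n$ satisfy $(\tau_n-\id)/\delta_n\to v$ locally uniformly, where
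$\delta_n\to0^+$. Then, in the sense of currents,
\begin{equation}\label{eq:derivative}
   (\tau_n^*T-T)/\delta_n\longrightarrow\Lcal_vT.
\end{equation}
Indeed, for a test form $\eta$ and large $n$, we have
$\langle\tau_n^*T,\eta\rangle=\langle T,(\tau_n^{-1})^*\eta\rangle$, and
$((\tau_n^{-1})^*\eta-\eta)/\delta_n$ converges uniformly to $-\Lcal_v\eta$.

The following lemma is the main tool of the paper. The dot denotes the
standard bilinear pairing.

\begin{lem}\label{lem:linear}
Let $U\subset\Cbb^k$ be a ball and $a:U\to\Cbb^n$ a measurable map. Let $V$ be
a real vector space of holomorphic maps $v:U\to\Cbb^n$, each satisfying
$\re(a\cdot v)=0$ almost everywhere. If $\dim_\Rbb V>2n^2$, then some nonzero
$v\in V$ satisfies $a\cdot v=0$ almost everywhere.
\end{lem}

\begin{proof}
Put $U^*:=\{\bar z\mid z\in U\}$, and let $\Mbb$ be the fraction field of
$\Ocal(U\times U^*)$. For $v\in V$, define
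\[
   v^\sharp(z,\zeta):=\bigl(v(z),\overline{v(\bar\zeta)}\bigr)
   \in\Ocal(U\times U^*)^{2n}.
\]
Let $E\subset\Mbb^{2n}$ be the $\Mbb$-span of these vectors. Choose a basis
$(\alpha_i,\beta_i)$ of the annihilator of $E$ with holomorphic entries. Thus
\begin{equation}\label{eq:annihilator}
   \alpha_i(z,\zeta)\cdot v(z)
   +\beta_i(z,\zeta)\cdot\overline{v(\bar\zeta)}=0\qquad(v\in V).
\end{equation}
As $i$ and $\zeta$ vary, the vectors $\alpha_i(\cdot,\zeta)\in\Ocal(U)^n$ span
a space of dimension at most $n$ over the fraction field of $\Ocal(U)$. Hence
there are $\zeta_1,\ldots,\zeta_n\in U^*$ such that the vectors
$\alpha_i(\cdot,\zeta_j)$ already span this space.

The conditions $v(\bar\zeta_1)=\cdots=v(\bar\zeta_n)=0$ amount to $2n^2$ real
linear equations, so they have a nonzero solution $v\in V$. By
\eqref{eq:annihilator}, we have $\alpha_i(\cdot,\zeta_j)\cdot v=0$ for all
$i,j$. By the choice of the $\zeta_j$, it follows that
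$\alpha_i(z,\zeta)\cdot v(z)=0$ for all $i,z,\zeta$. In other words,
$(v,0)\in E$. Write
\[
   q\,(v,0)=\sum_lq_lv_l^\sharp,
   \qquad v_l\in V,\quad q,q_l\in\Ocal(U\times U^*),\quad q\not\equiv0.
\]
Set $\zeta=\bar z$ and pair with $(a(z),\overline{a(z)})$. This gives
\[
   q(z,\bar z)\,a(z)\cdot v(z)
   =\sum_l2q_l(z,\bar z)\re\bigl(a(z)\cdot v_l(z)\bigr)=0
\]
almost everywhere. The real analytic function $q(z,\bar z)$ is not identically
zero, so it is nonzero almost everywhere.
\end{proof}

\begin{prop}\label{prop:dimension}
If $U$ is a connected open set meeting $J$, then
$\dim_\Rbb\gfrak(U)\leq2(k+1)^2$.
\end{prop}

\begin{proof}
Restriction to an open subset is injective, so we may assume that $U$ is a
ball on which $T=\ddc u$. Let $V$ be the space of pairs $(v,h)$ satisfying
\eqref{eq:killing}. It surjects onto $\gfrak(U)$. Suppose that
$\dim V>2(k+1)^2$. We apply Lemma~\ref{lem:linear} with
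$a=(\partial u/\partial z_1,\ldots,\partial u/\partial z_k,1)$ and obtain
$(v,h)\neq0$ with $vu+h=0$ almost everywhere. Necessarily $v\not\equiv0$.

Near a point where $v\neq0$, choose coordinates in which
$v=\partial/\partial z_1$, and a holomorphic function $h_1$ with
$\partial h_1/\partial z_1=h$. The real function $u+2\re h_1$ is a potential
of $T$, and its distributional derivative with respect to $z_1$ vanishes. It
is therefore independent of $z_1$, and $T^k=0$ near that point. So $\mu|_U$ is
carried by the proper analytic subset $\{v=0\}$. Hence $\mu(U)=0$, which is
impossible because $U$ meets $J$.
\end{proof}

\subsection{Rational Killing fields}

\begin{lem}\label{lem:poles}
Let $X$ be $\Pbb^k$ or $X_f$. Let $V$ be a finite-dimensional real vector
space of meromorphic vector fields on $X$ whose poles lie in an algebraic
hypersurface. If $f^*V\subset V$, then the elements of $V$ are holomorphic on
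$X$. If $X=\Cbb^k$, they are polynomial.
\end{lem}

\begin{proof}
Let $P$ be the smallest effective divisor on $X$ that bounds the poles of all
$w\in V$. The identity
\begin{equation}\label{eq:pushforward}
   w\circ f=Df\cdot f^*w
\end{equation}
gives $f^*P\leq P$. Since $\deg f^*P=d\deg P$, we get $P=0$.

Suppose that $X=\Cbb^k$. Fix a norm on $V$, and let $N(z)$ be the maximum of
$\|w(z)\|/\|z\|^2$ over the unit ball of $V$. For large $\|z\|$, we have
$\|f(z)\|\asymp\|z\|^d$ and $\|Df(z)\|=O(\|z\|^{d-1})$, so
\eqref{eq:pushforward} gives $N(f(z))\leq C\|z\|^{1-d}N(z)$. Choose $R$ such
that $N(f(z))\leq N(z)$ and $\|f(z)\|\geq2\|z\|$ whenever $\|z\|\geq R$.
Starting from a point with $\|z\|\geq R$, take successive preimages until the
norm drops below $R$. This shows that $N(z)$ is at most the maximum of $N$ on
the compact set $\{\|z\|\geq R\}\cap f(\{\|z\|\leq R\})$. Thus the elements of
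$V$ have polynomial growth.
\end{proof}

Let $\grat$ be the real vector space of rational vector fields on $\Pbb^k$
that are Killing on some nonempty Zariski open set.

\begin{prop}\label{prop:rational}
We have $\grat=\Lie\Gamma_f$, and $g^*\grat=\grat$ for every $g\in\Sigma_f$.
\end{prop}

\begin{proof}
A nonempty Zariski open set is connected and meets $J$. Hence $\grat$ is
finite-dimensional by Proposition~\ref{prop:dimension}. For $g\in\Sigma_f$,
the map $g^*:\grat\to\grat$ is injective, so it is bijective. By
Lemma~\ref{lem:poles}, the elements of $\grat$ are holomorphic on $\Pbb^k$.
Clearly $\Lie\Gamma_f\subset\grat$. It remains to show that the flow of any
$w\in\grat$ preserves $T$ globally.

Let $Z$ be a hypersurface outside which all elements of $\grat$ are Killing,
and choose $n$ with $d^n>\deg Z$. Put $v:=(f^n)^*w\in\grat$, and let $y$ be a
regular value of $f^n$. Apply B\'ezout's theorem to $Z$ and the preimage of a
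line through $y$ that is not contained in $f^n(Z)$. It shows that at most
$d^{(k-1)n}\deg Z<d^{kn}$ preimages of $y$ lie on $Z$. So $v$ is Killing near
some preimage of $y$, and $w$ is Killing near $y$.

Since $f^n\exp(tv)=\exp(tw)f^n$, the set of regular values of $f^n$ is
invariant under the flow of $w$. Therefore $\exp(tw)^*T=T$ on this set for all
real $t$. Neither current charges a hypersurface, so equality holds on
$\Pbb^k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}

\begin{proof}[Proof of (1)]
By Lemma~\ref{lem:compact}, $\Gamma_f$ is a compact Lie group and $\Sigma_f^e$
is compact. It suffices to show that each coset $\Gamma_fg\subset\Sigma_f^e$
is a neighborhood of $g$ in $\Sigma_f^e$.

The tangent space of $\End^k_e$ at $g$ is $H^0(\Pbb^k,g^*T\Pbb^k)$, and that
of the coset is $\{w\circ g\mid w\in\Lie\Gamma_f\}$. Choose a germ $S$ of real
submanifold at $g$ whose tangent space is complementary to that of the coset.
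Every map near $g$ has the form $\sigma g'$, with $\sigma\in\Gamma_f$ and
$g'\in S$ near $g$. If the assertion fails, there are thus maps
$g_n\in S\cap\Sigma_f^e$ with $g_n\neq g$ and $g_n\to g$. In a chart of
$\End^k_e$, put $\delta_n:=\|g_n-g\|$. Along a subsequence,
$(g_n-g)/\delta_n$ converges to a nonzero vector $\dot g$ tangent to $S$.

Near a point outside $\Crit(g)$, use a local inverse of $g$ to define
$\tau_n:=g^{-1}g_n$. Then $\tau_n^*T=T$, and $(\tau_n-\id)/\delta_n$ converges
to the rational vector field $v:=(Dg)^{-1}\dot g$. By \eqref{eq:derivative},
$v\in\grat$. Proposition~\ref{prop:rational} gives $v=g^*w$ with
$w\in\Lie\Gamma_f$. Hence $\dot g=w\circ g$ is tangent to the coset, a
contradiction.
\end{proof}

The cosets in $\Sigma_f^d$ are open and closed, and $f\Gamma_f^\circ$ is
connected. Therefore
\begin{equation}\label{eq:component}
   f\Gamma_f^\circ\subset\Gamma_ff.
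\end{equation}

\begin{proof}[Proof of (2) and (3)]
Let $\widehat\Gamma$ be the identity component of the compact group
$\{A\in\GL_{k+1}(\Cbb)\mid G\circ A=G\}$. It surjects onto $\Gamma_f^\circ$.
Choose a $\widehat\Gamma$-invariant Hermitian norm on $\Cbb^{k+1}$. By
\eqref{eq:component}, for each $A\in\widehat\Gamma$ there is a unique matrix
$A'$ with $FA=A'F$, and it satisfies $G\circ A'=G$. The map $A\mapsto A'$ is a
continuous endomorphism of $\widehat\Gamma$. Let $\theta$ be its differential.
For $w\in\Lie\widehat\Gamma$, we have
\begin{equation}\label{eq:theta}
   F\circ\exp(tw)=\exp(t\theta w)\circ F
\end{equation}
for real $t$, hence for complex $t$. Since $F$ is surjective and
$\|F(z)\|\asymp\|z\|^d$, the operator norms satisfy
\begin{equation}\label{eq:theta-norm}
   \|\exp(t\theta w)\|\asymp\|\exp(tw)\|^d\qquad(t\in\Cbb).
\end{equation}
The matrices $w$ and $\theta w$ are skew-Hermitian. Letting
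$t\to\pm i\infty$, we get $\|\theta w\|=d\|w\|$. Thus $\vartheta:=\theta/d$ is
a linear isometry of $\Lie\widehat\Gamma$, and
$\vartheta[v,w]=d[\vartheta v,\vartheta w]$. Taking the supremum of the norms
over unit vectors $v,w$ shows that the bracket vanishes. So $\widehat\Gamma$
is a torus. After simultaneous diagonalization, the unit ball of
$\Lie\widehat\Gamma$ is a polytope, so $\vartheta$ has finite order $m$. Then
$\theta^m=d^m\id$, which proves (2).

Suppose that $\Gamma_f$ is infinite, and choose a nonscalar
$w\in\Lie\widehat\Gamma$. Let $\lambda$ be the largest eigenvalue of $iw$. By
\eqref{eq:theta-norm}, the largest eigenvalue of $i\theta w$ is $d\lambda$.
Let $P$ and $P'$ be the orthogonal projections onto the corresponding
eigenspaces. Put $t=is$ in \eqref{eq:theta}, multiply by $\exp(-sd\lambda)$,
and let $s\to+\infty$. We obtain $FP=P'F$. Hence $F$ restricts to a finite
surjective map $F_+:\im P\to\im P'$, homogeneous of degree $d$. Its Jacobian
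determinant $j_+$ is a nonconstant homogeneous polynomial. Since
$P'DF(z)=DF_+(Pz)P$, the hypersurface $\{j_+(Pz)=0\}$ lies in $\Crit(f)$.

Replacing $w$ by $-w$ gives a second hypersurface in $\Crit(f)$. In an
eigenbasis of $w$, the two equations involve disjoint sets of variables. So
the two hypersurfaces have no common component, and $\Crit(f)$ is reducible.
This proves (3).
\end{proof}

\section{Local symmetries and functional relations}\label{sect:local}

\subsection{A repeller contained in no hypersurface}

\begin{lem}\label{lem:repeller}
Let $W$ be a chart meeting $J$. There are a ball $B$ meeting $J$ with
$3B\Subset W$, an integer $N\geq1$, and inverse branches
$\phi_1,\ldots,\phi_r:3B\to B$ of $f^N$ with the following property. For a
word $I=(i_1,\ldots,i_j)$, put $\phi_I:=\phi_{i_1}\cdots\phi_{i_j}$. Then no
nonzero holomorphic function on $3B$ vanishes on
\[
   E:=\bigcap_{j\geq1}\ \bigcup_{|I|=j}\phi_I(\overline B).
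\]
\end{lem}

The maps $\phi_i$ uniformly contract the Kobayashi metric of $3B$. So the
diameter of $\phi_I(3B)$ tends to $0$ as $|I|\to\infty$. The set $E$ is a
nonempty compact subset of $B$ with $E=\bigcup_i\phi_i(E)$. Each $\phi_I$ has
an attracting fixed point, and these fixed points are dense in $E$.

\begin{proof}
Choose $\eps>0$ with $\mu(W)>2\eps$, and a compact set
$L\subset(J\cap W)\setminus Z_\eps$ with $\mu(L)>2\eps$. Choose balls
$B_1,\ldots,B_s$ centered at points $x_i\in L$ such that
$3B_i\Subset W\cap B_{x_i}$ and the balls $\frac12B_i$ cover $L$. Let $n$ be
large. By Corollary~\ref{cor:branches}, for each $i$ there is an index $i'$
such that at least $\eps d^{kn}/s$ inverse branches of $f^n$ map $3B_i$ into
$B_{i'}$. The map $i\mapsto i'$ has a cycle, say of length $l$. Let $B$ be a
ball in this cycle, and put $N:=nl$. Composing along the cycle gives $r$
distinct inverse branches $3B\to B$ of $f^N$, where
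\[
   r\geq(\eps d^{kn}/s)^l>d^{(k-1)N}.
\]

Suppose that $E$ lies in a hypersurface $Y$ of $3B$. Each $\phi_I^{-1}(Y)$ is
a hypersurface of $3B$ containing $E$. By Lelong's inequality, its volume is
at least a constant $c_0>0$ independent of $I$. The images of the $\phi_I$
with $|I|=j$ are disjoint, so
\[
   c_0r^j\leq\int_{Y\cap B}(f^{Nj})^*\omega^{k-1}
   =d^{(k-1)Nj}\int_{Y\cap B}\omega_{Nj}^{k-1}.
\]
By \eqref{eq:omega-n} and the Chern--Levine--Nirenberg inequality, the last
integral is bounded independently of $j$. This contradicts $r>d^{(k-1)N}$.
\end{proof}

\subsection{Finiteness of local symmetries}

\begin{thm}\label{thm:local}
If $f$ is nonspecial and $U$ is a ball meeting $J$, then $\Kcal(U;a,b)$ is
finite for all $0<a\leq b$.
\end{thm}

\begin{proof}
Suppose not. By Lemma~\ref{lem:compact}, there is a sequence
$\sigma_n\to\sigma$ in $\Kcal(U;a,b)$ with $\sigma_n\neq\sigma$. Write
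$\sigma^*T=cT$. The forms $\sigma^*\omega_j^k$ converge to $c^k\mu|_U\neq0$,
so the critical set of $\sigma$ is a proper analytic subset of $U$. Hence
$\sigma$ is injective near some point of $J$. On a small ball $W$ around this
point, the maps $\tau_n:=\sigma^{-1}\sigma_n$ are defined for large $n$ and
satisfy
\[
   \tau_n\neq\id,\qquad\tau_n\to\id,\qquad\tau_n^*T=c_nT
\]
for some $c_n>0$. Apply Lemma~\ref{lem:repeller} to $W$.

\smallskip
\textbf{Step 1: Expansion along $E$.}
Choose $\delta_*>0$ such that, for every $i$, the closed
$\delta_*$-neighborhood of $\phi_i(\overline B)$ lies in $\phi_i(3B)$. Let
$z\in E$, and choose $i_1,i_2,\ldots$ with
$z\in\phi_{i_1}\cdots\phi_{i_j}(E)$ for all $j$. Suppose that
$\dist(f^{Nj}(z'),f^{Nj}(z))\leq\delta_*$ for all $j\geq0$. Then
$f^{Nj}(z')\in\phi_{i_{j+1}}(3B)$ for all $j$. Hence
$z'\in\phi_{i_1}\cdots\phi_{i_j}(3B)$ for all $j$, and $z'=z$.

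\smallskip
\textbf{Step 2: Renormalization.}
For a map $\tau$ and a set $A$, put $|\tau|_A:=\sup_{y\in A}\dist(\tau(y),y)$.
Set $\delta_n:=|\tau_n|_B$, so that $\delta_n\to0^+$. Fix $n$ with
$\delta_n<\delta_*$. By Lemma~\ref{lem:repeller}, there is $z\in E$ with
$\tau_n(z)\neq z$. With $i_1,i_2,\ldots$ as in Step~1, define
\[
   \tau_{n,j}:=f^{Nj}\,\tau_n\,\phi_{i_1}\cdots\phi_{i_j}:3B\to\Pbb^k
   \qquad(j\geq0).
\]
Then $\tau_{n,j}^*T=c_nT$. Let $\Lambda$ be a Lipschitz constant of $f^N$.
Since $\tau_{n,j+1}=f^N\tau_{n,j}\phi_{i_{j+1}}$ and
$\phi_{i_{j+1}}(3B)\subset B$, we have
\[
   |\tau_{n,j+1}|_{3B}\leq\Lambda\,|\tau_{n,j}|_B.
\]
The map $\tau_{n,j}$ sends $f^{Nj}(z)\in B$ to $f^{Nj}(\tau_n(z))$. By Step~1,
$|\tau_{n,j}|_B>\delta_n$ for some $j$. Take the least such $j$, which is
positive, and put $\rho_n:=\tau_{n,j}$. Then
\begin{equation}\label{eq:doubling}
   \delta_n<|\rho_n|_B\leq|\rho_n|_{3B}\leq\Lambda\delta_n,
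   \qquad\rho_n^*T=c_nT.
\end{equation}

\smallskip
\textbf{Step 3: The limit vector field.}
By \eqref{eq:doubling} and Montel's theorem, a subsequence of
$(\rho_n-\id)/\delta_n$ converges locally uniformly on $3B$ to a nonzero
holomorphic vector field $v$. Since $T\neq0$ on $3B$, \eqref{eq:derivative}
gives $\Lcal_vT=\gamma T$ for some $\gamma\in\Rbb$. Every field $\phi_I^*v$
satisfies the same equation. So $\phi_I^*v-v$ is Killing on $3B$, and it
vanishes because $f$ is nonspecial. At the fixed point $p$ of $\phi_I$, this
gives $D\phi_I(p)v(p)=v(p)$, hence $v(p)=0$. Thus $v$ vanishes on $E$,
contrary to Lemma~\ref{lem:repeller}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:LP}}

\begin{defi}
A subsemigroup $\Scal\subset\End^k$ is \emph{thin} if the number of
$g\in\Scal$ with $D\leq\deg g<2D$ is bounded independently of $D\geq1$.
\end{defi}

\begin{prop}\label{prop:thin}
If $f$ is nonspecial, then $\Sigma_f$ is thin.
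\end{prop}

\begin{proof}
Take $B$, $N$ and $\phi_1$ from Lemma~\ref{lem:repeller}. For every $j\geq0$,
the map $g\mapsto g\phi_1^j|_B$ sends
$\{g\in\Sigma_f\mid d^{Nj}\leq\deg g<d^{N(j+1)}\}$ injectively into
$\Kcal(B;1,d^N)$. The latter set is finite by Theorem~\ref{thm:local}.
\end{proof}

\begin{lem}\label{lem:relations}
Let $\Scal$ be thin, and let $f,g\in\Scal$ have degrees $d,e\geq2$. Then:
\begin{enumerate}
\item $\Scal=\Fcal\langle f\rangle$ for a finite set $\Fcal\subset\Scal$;
\item $f^ngf^r=f^{n+r}g$ for some $n,r\geq1$;
\item $f^ag^b=f^{2a}$ and $g^bf^a=g^{2b}$ for some $a,b\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The sets $\Scal_j:=\{h\in\Scal\mid d^j\leq\deg h<d^{j+1}\}$ have bounded
cardinality. Since $f$ is surjective, $h\mapsto hf$ is an injection
$\Scal_j\to\Scal_{j+1}$. It is therefore bijective for all large $j$.

(2) By (1), there are $q\in\Fcal$ and $n,r\geq1$ with $f^ng=qf^i$ and
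$f^{n+r}g=qf^{i'}$. Comparing degrees gives $i'=i+r$.

(3) Apply (1) with $g$ in place of $f$. We find $n,t\geq1$ and $q$ with
$f^n=qg^i$ and $f^{n+t}=qg^{i+s}$. Here $d^t=e^s$, so $s\geq1$ and
$f^ng^s=f^{n+t}$. By induction, $f^ng^{js}=f^{n+jt}$ for all $j\geq1$.
Symmetrically, there are $n',s',t'\geq1$ with $d^{t'}=e^{s'}$ and
$g^{n'}f^{jt'}=g^{n'+js'}$ for all $j\geq1$. The vectors $(t,s)$ and $(t',s')$
are proportional. Let $(a,b)$ be a common multiple with $a\geq n$ and
$b\geq n'$. Composing on the left with $f^{a-n}$ and $g^{b-n'}$, respectively,
gives the two identities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LP}]
Proposition~\ref{prop:thin} and Lemma~\ref{lem:relations} give
$\Sigma_f=\Fcal\langle f\rangle$ and $(1)\Rightarrow(2)$. The remaining
implications hold for all $f$ and $g$.

Clearly $(2)\Rightarrow(5)$. Beaumont \cite[Theorem~1.1]{Beaumont1} proved
that two endomorphisms polarized by the same line bundle freely generate a
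semigroup if their preperiodic sets differ. This is $(5)\Rightarrow(4)$. The
implication $(4)\Rightarrow(1)$ is a theorem of Yuan--Zhang~\cite{YZ1,YZ2}.

Put $\Delta_j:=\{(f^{aj}(z),g^{bj}(z))\mid z\in\Pbb^k\}$. If (2) holds, then
$(f^{2a}(z),g^{2b}(z))=(f^a(y),g^b(y))$ with $y=g^b(z)$. So
$\Delta_2=\Delta_1$, which gives (3). If (3) holds, both projections of
$\bigcup_j\Delta_j$ have finite fibers. A point then has finite orbit under
$f^a$ exactly when it has finite orbit under $g^b$, which gives (4).

For the last assertion we use the image--fiber principle of~\cite{Z1}. Let
$\Scal$ be the semigroup of regular polynomial endomorphisms of degree at
least $2$ in $\Sigma_f$. Restriction to $\Pi$ preserves degrees and maps
$\Scal$ into $\Sigma_{f_\Pi}$, which is thin by Proposition~\ref{prop:thin}.
By \cite[Theorem~1.2]{Z1}, two elements of $\Scal$ with the same restriction
differ by postcomposition with an affine map that preserves $J$ and is the
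identity on $\Pi$. By \cite[Theorem~1.5]{Z1}, there are at most $d$ such
affine maps when $f$ is not affinely conjugate to a homogeneous map. Hence
$\Scal$ is thin, and Lemma~\ref{lem:relations} gives $(1)\Rightarrow(2)$.
\end{proof}

\section{Analytic continuation of Killing fields}\label{sect:continuation}

In this section $f$ is special. Let $m$ be the maximum of $\dim\gfrak(U)$ over
the connected open sets $U$ meeting $J$. By Proposition~\ref{prop:dimension},
$1\leq m<\infty$. Fix a ball $U$ meeting $J$ with $\dim\gfrak(U)=m$, and a
ball $U'\Subset U$ meeting $J$.

\subsection{Comparison of inverse branches}

\begin{lem}\label{lem:pairs}
Let $W\subset\Pbb^k$ be a nonempty connected open set. The number of pairs of
inverse branches $\phi,\psi:W\to U'$ of $f^n$ with
$\phi^*\gfrak(U)\neq\psi^*\gfrak(U)$ is $O(d^{(2k-1)n})$.
\end{lem}

\begin{proof}
Let
\[
   R_n:=\{(y,y')\in\Pbb^k\times\Pbb^k\mid f^n(y)=f^n(y')\}.
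\]
It has pure dimension $k$, and its projections $p_1,p_2$ to $\Pbb^k$ are
finite of degree $d^{kn}$. Let $Y$ be an irreducible component of the analytic
set $R_n\cap(U\times U)$. Let $Y^\circ\subset Y$ be the set where neither $y$
nor $y'$ is critical for $f^n$. It is the complement of a proper analytic
subset of $Y$, so it is connected. Locally, $Y^\circ$ is the graph of a
biholomorphism $h$ with $f^nh=f^n$, hence with $h^*T=T$. By the identity
theorem, the equality of spaces of germs
\[
   h^*\gfrak(U)=\gfrak(U)
\]
holds either at every point of $Y^\circ$ or at none. In the second case we
call $Y$ \emph{bad}. Let $R_n'$ be the union of the bad components.

If $y\in J$, both sides of the equality are $m$-dimensional spaces of Killing
fields near $y$, and they coincide by the maximality of $m$. So
$p_1(Y^\circ)\cap J=\varnothing$ for every bad $Y$. The measure
$(p_1^*T)^k\wedge[Y]$ therefore vanishes on $Y^\circ$. It does not charge
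proper analytic subsets of $Y$, because $T$ has continuous potentials. Thus
$(p_1^*T)^k\wedge[R_n']=0$.

Let $\chi\geq0$ be a smooth function with compact support in $U\times U$,
equal to $1$ on $U'\times U'$. Put
$S_n:=\sum_{j=0}^{k-1}(p_1^*\omega_n)^j\wedge(p_1^*T)^{k-1-j}$. Using
\eqref{eq:omega-n} and integrating by parts, we get
\begin{align*}
   \int_{R_n'}\chi\,(p_1^*\omega_n)^k
   &=\int_{R_n'}\chi\,\bigl((p_1^*\omega_n)^k-(p_1^*T)^k\bigr)
    =\int_{R_n'}(u_n\circ p_1)\,\ddc\chi\wedge S_n\\
   &\leq Cd^{-n}\int_{R_n}(p_1^*\omega+p_2^*\omega)\wedge S_n.
\end{align*}
The last integral depends only on cohomology classes, so we may replace
$\omega$ and $T$ by $\omega_n$ in it. Since $p_1^*\omega_n=p_2^*\omega_n$ on
$R_n$, it equals $2kd^{kn}$. The left-hand side is thus $O(d^{(k-1)n})$.

A pair $(\phi,\psi)$ as in the statement gives an open subset
$(\phi,\psi)(W)$ of $R_n'\cap(U'\times U')$. Distinct pairs give disjoint
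subsets, and each contributes $d^{-kn}\int_W\omega^k$ to the left-hand side.
The lemma follows.
\end{proof}

By a \emph{local system} of vector fields we mean a locally constant subsheaf
of real vector spaces in the sheaf of vector fields.

\begin{prop}\label{prop:local-system}
There are an algebraic hypersurface $Z$ and a local system $\Vcal$ of Killing
fields of rank $m$ on $\Omega:=\Pbb^k\setminus Z$ such that $f^*\Vcal=\Vcal$
on $\Omega':=(\Omega\cap f^{-1}(\Omega))\setminus\Crit(f)$.
\end{prop}

\begin{proof}
Choose an open set $O\Subset U'$ and $\eps>0$ with $\mu(O)>2\eps$, and put
$Z:=Z_\eps$. For $x\in\Omega$, replace $B_x$ by a small convex Fubini--Study
ball centered at $x$ and contained in $\Omega$. The intersections
$B_x\cap B_{x'}$ are then connected. Let $A_n(x)$ be the set of inverse
branches $B_x\to U'$ of $f^n$. By Corollary~\ref{cor:branches},
$\#A_n(x)\geq\eps d^{kn}$ for large $n$.

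Partition $A_n(x)$ according to the value of
$\phi^*\gfrak(U)\subset\gfrak(B_x)$, and let $a_1\geq a_2\geq\cdots$ be the
sizes of the classes. Lemma~\ref{lem:pairs} gives
\[
   a_1\,\#A_n(x)\geq\sum_ia_i^2\geq(\#A_n(x))^2-O(d^{(2k-1)n}).
\]
So $a_1/\#A_n(x)\to1$. For large $n$, let $V_n(x)$ be the space given by the
largest class. Suppose that $B_x\cap B_{x'}\neq\varnothing$. Then
\begin{equation}\label{eq:overlap}
   V_n(x)=V_n(x')\quad\text{on }B_x\cap B_{x'}\quad\text{for all large }n.
\end{equation}
Indeed, otherwise the two largest classes would give, for arbitrarily large
$n$, at least $(\eps d^{kn}/2)^2$ of the pairs counted in
Lemma~\ref{lem:pairs} with $W=B_x\cap B_{x'}$.

By \eqref{eq:overlap} and the identity theorem, the set of $x\in\Omega$ for
which the sequence $V_n(x)$ is eventually constant is open and closed. It
contains the nonempty set $J\cap\Omega$, where $V_n(x)=\gfrak(B_x)$ by the
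maximality of $m$. Hence it equals $\Omega$. The eventual values agree on
overlaps and define the local system $\Vcal$.

The local systems $f^*\Vcal$ and $\Vcal$ on $\Omega'$ have rank $m$ and
consist of Killing fields. They agree near any point of $J\cap\Omega'$, again
by maximality. As $\Omega'$ is connected, they agree everywhere.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}

Assume that no irreducible component of $C_f$ is preperiodic. We show that
$\Gamma_f$ is infinite.

Call a point of $\Pbb^k$ \emph{tame} if it has a neighborhood $W$ carrying $m$
meromorphic vector fields that form a basis of $\Vcal$ on $W\setminus Z$. The
tame points form an open set containing $\Omega$. Call an irreducible
hypersurface $D$ \emph{tame} if it contains a tame point.

If $D\subset Z$ is tame, then all points of the connected set
$D\setminus\Sing Z$ are tame. To see this, take a polydisc in which
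$Z=D=\{z_1=0\}$, and suppose that it contains a tame point of $D$. Then
$\Vcal$ has trivial monodromy around $\{z_1=0\}$. Expand its sections in
Laurent series in $z_1$. The coefficients of sufficiently negative order
vanish on an open set, hence identically. So the whole polydisc is tame, and
the claim follows by connectedness.

Applying $f^*\Vcal=\Vcal$ near a general point of an irreducible hypersurface
$D$, we obtain:
\begin{enumerate}
\item[(a)] if $f(D)$ is tame, then $D$ is tame;
\item[(b)] if $D$ is tame and $D\not\subset\Crit(f)$, then $f(D)$ is tame.
\end{enumerate}

Let $\Bcal$ be the reduced divisor formed by the irreducible hypersurfaces
that meet $X_f$ and are not tame. It is supported on $Z$. By (a),
$f(\Bcal)\subset\Bcal$. So every component of $f^{-1}(\Bcal)$ is preperiodic.
These components meet $X_f$, so by assumption none of them is critical. By
(b), we get $f^*\Bcal\leq\Bcal$. Comparing degrees gives $\Bcal=0$.

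Thus $\Vcal$ extends to a local system of meromorphic vector fields on
$X_f\setminus\Sing Z$. This set is simply connected, so the global sections
form a space $V$ of dimension $m$. By Levi's extension theorem they are
meromorphic on $X_f$. Their poles lie in $Z$, and $f^*V=V$. By
Lemma~\ref{lem:poles}, they are rational vector fields. They are Killing on
$\Omega$, so $0\neq V\subset\grat$. By Proposition~\ref{prop:rational},
$\Gamma_f$ is infinite. \qed

\section{The critical set and generic measure rigidity}\label{sect:generic}

\subsection{Proof of Theorem~\ref{thm:explicit}}

Put $C:=C_f$, so that $\Crit(f)$ is $C$ or $C\cup\Pi$. The group $\Gamma_f$ is
finite, by hypothesis or by Theorem~\ref{thm:finite}(3). By
Theorem~\ref{thm:criterion}, $f$ is nonspecial. So $\Sigma_f$ is thin, and
Lemma~\ref{lem:relations} applies to it.

Let $g\in\Sigma_f$ have degree $e\geq2$. We show that $g=g_1f$ for some
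endomorphism $g_1$. Then $f^*(g_1^*T)=f^*((e/d)T)$, so $g_1\in\Sigma_f$ by
\eqref{eq:Sigma}, and the theorem follows by induction on $e$.

For a finite surjective morphism $h$ of normal varieties and an irreducible
hypersurface $D$ of the source, let $\nu_h(D)$ be the ramification index of
$h$ along $D$. It is the local degree of $h$ at a general point of $D$, and it
is multiplicative under composition.

\smallskip
\textbf{Step 1: No $h\in\Sigma_f$ of degree at least $2$ maps $C$ into
$\Crit(f)$.}
Suppose that $h(C)=C$. A relation $f^ah^b=f^{2a}$ then gives
$f^a(C)=f^{2a}(C)$, which is excluded. Suppose that $f\in\Poly^k_d$ and
$h(C)=\Pi$. By Lemma~\ref{lem:relations}(2), some $f^nh$ commutes with some
$f^r$. So $f^{jr}(C)\subset(f^nh)^{-1}(\Pi)$ for all $j\geq0$. Again $C$ would
be preperiodic.

\smallskip
\textbf{Step 2: Local factorization along $C$.}
Apply Step~1 to the maps $f^j$ with $j\geq1$ and $f^jg$ with $j\geq0$. This
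gives
\[
   \nu_{f^j}(C)=\nu_f(C),\qquad\nu_{f^jg}(C)=\nu_g(C)\qquad(j\geq1).
\]
From a relation $f^{n+r}g=f^ngf^r$, we deduce that $\nu_g(C)\geq\nu_f(C)$. Now
write a relation $f^ag^b=f^{2a}$ as $hg=f^{2a}$, where $h:=f^ag^{b-1}$. Then
\[
   \nu_h(g(C))\,\nu_g(C)=\nu_f(C),
\]
so $\nu_h(g(C))=1$. For a general $x\in C$, the map $h$ is thus injective near
$g(x)$. Since $hg=f^{2a-1}f$, we conclude that, for $y,y'$ near $x$,
\begin{equation}\label{eq:local-factor}
   f(y)=f(y')\quad\Longrightarrow\quad g(y)=g(y').
\end{equation}

\smallskip
\textbf{Step 3: Global factorization.}
Let $Y$ be the normalization of the image of
$(f,g):\Pbb^k\to\Pbb^k\times\Pbb^k$. We obtain finite surjective morphisms
$p:\Pbb^k\to Y$ and $q,q':Y\to\Pbb^k$ with $f=qp$ and $g=q'p$. The
normalization map is injective over a Zariski dense open set, so
\eqref{eq:local-factor} gives $\nu_p(C)\geq\nu_f(C)$. Hence $q$ is unramified
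along $p(C)$. Every other irreducible hypersurface of $Y$ meeting
$q^{-1}(X_f)$ is the image under $p$ of a hypersurface along which $f$ is
unramified. So $q$ is unramified in codimension one over $X_f$. By purity of
the branch locus, it is \'etale over $X_f$. Since $X_f$ is simply connected
and $Y$ is irreducible, $q$ has degree one. Being finite, it is an
isomorphism. Therefore $g=(q'q^{-1})f$. \qed

\subsection{The critical set of a general map}

From now on $k\geq2$, and $\Pcal$ is $\End^k_d$ or $\Poly^k_d$. Indices of
affine coordinates are read modulo $k$.

\begin{thm}[Gauthier--Taflin--Vigny {\cite{GTV}}]\label{thm:GTV}
Let $k,d\geq2$.
\begin{enumerate}
\item The maps $f\in\End^k_d$ for which $\Crit(f)$ is preperiodic are not
Zariski dense.
\item For a general $f\in\Poly^2_d$, the curve $C_f$ contains only finitely
many preperiodic points.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:general-critical}
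For a general $f\in\Pcal$, the hypersurface $C_f$ is irreducible and not
preperiodic.
\end{lem}

\begin{proof}
Let $\Pcal=\End^k_d$. Irreducibility is a theorem of
Olechnowicz--Weinreich~\cite{OW}; over $\Cbb$ one can argue as follows. For
each $z\neq0$, the linear map $F\mapsto DF(z)$ is onto the space of square
matrices of size $k+1$. The determinant hypersurface is smooth outside a set
of codimension $4$. By generic smoothness, for general $F$ the singular locus
of $\{\det DF=0\}\subset\Pbb^k$ is empty or has codimension at least $4$ in
$\Pbb^k$. Two distinct components would meet in codimension $2$. So $C_f$ is
irreducible. It is not preperiodic for general $f$, by
Theorem~\ref{thm:GTV}(1).

Let $\Pcal=\Poly^k_d$. The polynomial $\det Df$ always has degree $k(d-1)$, so
its irreducibility is a Zariski open condition. Let $p$ be a polynomial of
degree $d$ whose derivative has simple roots, and take
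$f(z)=(p(z_i)+z_{i+1})_{1\leq i\leq k}$. Then
\[
   \det Df=p'(z_1)\cdots p'(z_k)+(-1)^{k-1}.
\]
As a polynomial in $z_1$, this is primitive. Its reciprocal polynomial
satisfies Eisenstein's criterion at the prime $z_2-\alpha$, where
$p'(\alpha)=0$. So it is irreducible.

A preperiodic curve contains infinitely many preperiodic points. Hence
Theorem~\ref{thm:GTV}(2) finishes the proof when $k=2$. When $k\geq3$, note
that $f^j(C_f)\cap\Pi=f_\Pi^j(\Crit(f_\Pi))$ for all $j\geq0$. If $C_f$ is
preperiodic, then so is $\Crit(f_\Pi)$. We conclude by
Theorem~\ref{thm:GTV}(1), since $f\mapsto f_\Pi$ maps $\Poly^k_d$ onto
$\End^{k-1}_d$.
\end{proof}

\subsection{Linear symmetries of a general map}

Following \cite[Section~7]{Z1}, let $H_f$ be the group of
$\sigma\in\PGL_{k+1}(\Cbb)$ such that $f\sigma=\kappa_f(\sigma)f$ for some
$\kappa_f(\sigma)\in\PGL_{k+1}(\Cbb)$. It is the stabilizer of the linear
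system defining $f$, and $\kappa_f$ is a homomorphism. The second property in
the next lemma is the rigidity condition introduced there. We need it for a
single map, which lies in both parameter spaces.

\begin{lem}\label{lem:example}
There is $f_0\in\Poly^k_d$ such that $H_{f_0}$ is finite and
$\kappa_{f_0}^{-1}(H_{f_0})=\{\id\}$.
\end{lem}

\begin{proof}
For $c\in\Cbb^k$, put $f_0(z):=(z_i^d+z_{i+1}+c_i)_{1\leq i\leq k}$. The group
$H:=H_{f_0}$ does not depend on $c$, and
\[
   \det Df_0=d^k(z_1\cdots z_k)^{d-1}+(-1)^{k-1}.
\]
The components of $C_{f_0}$ have degree $k\geq2$, so $\Pi$ is the only
hyperplane in $\Crit(f_0)$.

Let $\sigma\in H$. It preserves $\Crit(f_0)$, hence $\Pi$. So $\sigma$ and
$\kappa_{f_0}(\sigma)$ are affine. By the chain rule, $(\det Df_0)\circ\sigma$
is a constant multiple of $\det Df_0$. The terms of degree $k(d-1)$ show that
$\sigma(z)_i=a_iz_{\pi(i)}+b_i$ for a permutation $\pi$ and nonzero $a_i$. The
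terms of degree $k(d-1)-1\geq1$ then show that all $b_i$ vanish. Thus
\[
   (f_0\sigma)_i=a_i^dz_{\pi(i)}^d+a_{i+1}z_{\pi(i+1)}+c_i.
\]
This is an affine function of the coordinates of $f_0$, which forces
$\pi(i+1)=\pi(i)+1$ and $a_{i+1}=a_i^d$. In particular $a_i^{d^k-1}=1$, so $H$
is a finite group of linear maps. Moreover,
\[
   \kappa_{f_0}(\sigma)(z)=M_\sigma(z-c)+c,
   \qquad(M_\sigma z)_i:=a_{i+1}z_{\pi(i)},
\]
and $M_\sigma\neq\id$ if $\sigma\neq\id$. Choose $c$ fixed by none of the
finitely many $M_\sigma$ with $\sigma\neq\id$. For $\sigma\neq\id$, the map
$\kappa_{f_0}(\sigma)$ then moves the origin, so it is not in $H$.
\end{proof}

Put $H_f^1:=H_f$, $H_f^{j+1}:=\kappa_f^{-1}(H_f^j)$ and
$H_f^\infty:=\bigcap_jH_f^j$. The groups $H_f^j$ decrease, and the sequence is
constant as soon as two consecutive terms agree. Also
$\kappa_f(H_f^\infty)\subset H_f^\infty$.

\begin{lem}\label{lem:general-symmetry}
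For a general $f\in\Pcal$, the group $H_f$ is finite and
$H_f^\infty=\{\id\}$.
\end{lem}

\begin{proof}
The dimension of a stabilizer is upper semicontinuous. By
Lemma~\ref{lem:example}, $H_f$ is finite on a Zariski dense open subset
$\Pcal_1\subset\Pcal$. These groups are the fibers of a quasi-finite morphism
of finite type, so their orders are bounded by some $M$. Hence
$H_f^\infty=H_f^M$ on $\Pcal_1$. By Chevalley's theorem,
\[
   \Pcal_2:=\{f\in\Pcal_1\mid H_f^\infty\neq\{\id\}\}
\]
is constructible. We must show that it is not Zariski dense.

First, $H_f^\infty\subset\Gamma_f$ for $f\in\Pcal_1$. Indeed, if
$\sigma\in H_f^\infty$, then $f^n\sigma=\tau_nf^n$ with $\tau_n$ in the finite
group $H_f^\infty$. So $\sigma^*\omega_n=d^{-n}(f^n)^*\tau_n^*\omega$
converges to $T$, and $\sigma^*T=T$.

Suppose that $\Pcal_2$ is Zariski dense. Being constructible, it is dense in
the Euclidean topology, so it contains a sequence $f_n\to f_0$. Fix a
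neighborhood of $\id$ in $\PGL_{k+1}(\Cbb)$ containing no nontrivial subgroup,
and choose $\sigma_n\in H_{f_n}^\infty$ outside it. By \eqref{eq:lift-bound},
the groups $\Gamma_{f_n}$ lie in a common compact subset of
$\PGL_{k+1}(\Cbb)$. Along a subsequence, $\sigma_n$, $\kappa_{f_n}(\sigma_n)$
and $\kappa_{f_n}^2(\sigma_n)$ therefore converge to automorphisms
$\sigma\neq\id$, $\tau$ and $\tau'$. They satisfy $f_0\sigma=\tau f_0$ and
$f_0\tau=\tau'f_0$, contrary to Lemma~\ref{lem:example}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Consider the set of $f\in\Pcal(\Cbb)$ for which a conclusion of
Lemma~\ref{lem:general-critical} or Lemma~\ref{lem:general-symmetry} fails.
It is not Zariski dense, and it is invariant under the field automorphisms of
$\Cbb$. The complement $\Ucal$ of its Zariski closure is thus a dense open
subset defined over $\Qbb$.

Let $f\in\Ucal(\Cbb)$. By \eqref{eq:component}, $\Gamma_f^\circ\subset H_f$.
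So the compact group $\Gamma_f$ is finite, and Theorem~\ref{thm:explicit}
gives $\Sigma_f=\Gamma_f\langle f\rangle$. In particular,
$f\Gamma_f\subset\Sigma_f^d=\Gamma_ff$. This means that $\Gamma_f\subset H_f$
and $\kappa_f(\Gamma_f)\subset\Gamma_f$. Hence
$\Gamma_f\subset H_f^\infty=\{\id\}$, and $\Sigma_f=\langle f\rangle$.
\end{proof}

\section{Applications to semigroups and centralizers}\label{sect:applications}

\begin{proof}[Proof of Theorem~\ref{thm:applications}]
(1) Let $\Scal\ni f$ be finitely generated, and suppose that it contains no
free semigroup of rank two. By Theorem~\ref{thm:LP}, every element of $\Scal$
of degree at least $2$ lies in $\Sigma_f$. If $\sigma\in\Scal$ has degree one,
then $f\sigma\in\Sigma_f$. This gives $d\,\sigma^*T=(f\sigma)^*T=dT$, so
$\sigma\in\Sigma_f$ as well. By Proposition~\ref{prop:thin}, $\Scal$ is thin.
If the generators have degree at most $D$, a word of length at most $n$ has
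degree at most $D^n$. A thin semigroup has $O(n)$ such elements, so $\Scal$
has linear growth.

(2) Let $g\in\End^k_e$ commute with $f^n$. Then $S:=e^{-1}g^*T$ has mass one
and continuous potentials, and $(f^n)^*S=d^nS$. Hence $S=T$. So $C(f^\infty)$
is a subsemigroup of $\Sigma_f$ containing $f$, and it is thin. By
Lemma~\ref{lem:relations}(1), $C(f^\infty)=\Fcal\langle f\rangle$ for a finite
subset $\Fcal\subset C(f^\infty)$. It remains to choose $N$ such that $f^N$
commutes with every element of $\Fcal$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BER}
M.~S. Baouendi, P.~Ebenfelt, and L.~P. Rothschild,
\emph{Real submanifolds in complex space and their mappings},
Princeton Univ. Press, 1999.

\bibitem{Beardon}
A.~F. Beardon, \emph{Polynomials with identical Julia sets},
Complex Variables Theory Appl. \textbf{17} (1992), 195--200.

\bibitem{Beaumont1}
A.~Beaumont, \emph{A uniform Tits alternative for endomorphisms of the
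projective line}, arXiv:2504.14263; to appear in Algebra Number Theory.

\bibitem{Beaumont2}
A.~Beaumont, \emph{On the centralizers of endomorphisms of the projective
line}, arXiv:2512.13523.

\bibitem{BT}
E.~Bedford and B.~A. Taylor, \emph{Uniqueness for the complex Monge--Amp\`ere
equation for functions of logarithmic growth},
Indiana Univ. Math. J. \textbf{38} (1989), 455--469.

\bibitem{BHPT}
J.~P. Bell, K.~Huang, W.~Peng, and T.~J. Tucker, \emph{A Tits alternative for
endomorphisms of the projective line},
J. Eur. Math. Soc. \textbf{26} (2024), 4903--4922.

\bibitem{Blocki}
Z.~B{\l}ocki, \emph{Uniqueness and stability for the complex Monge--Amp\`ere
equation on compact K\"ahler manifolds},
Indiana Univ. Math. J. \textbf{52} (2003), 1697--1701.

\bibitem{BD}
J.-Y. Briend and J.~Duval, \emph{Deux caract\'erisations de la mesure
d'\'equilibre d'un endomorphisme de $\Pbb^k(\Cbb)$},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{93} (2001), 145--159.

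\bibitem{DS02}
T.-C. Dinh and N.~Sibony, \emph{Sur les endomorphismes holomorphes permutables
de $\Pbb^k$}, Math. Ann. \textbf{324} (2002), 33--70.

\bibitem{DS10}
T.-C. Dinh and N.~Sibony, \emph{Dynamics in several complex variables:
endomorphisms of projective spaces and polynomial-like mappings},
in Holomorphic dynamical systems, Lecture Notes in Math. 1998, Springer, 2010,
165--294.

\bibitem{Duj}
R.~Dujardin, \emph{Polynomial automorphisms of $\Cbb^2$ with the same
equilibrium measure}, arXiv:2610.37600.

\bibitem{GTV}
T.~Gauthier, J.~Taflin, and G.~Vigny, \emph{Sparsity of postcritically finite
maps of $\Pbb^k$ and beyond: a complex analytic approach},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{143} (2026), 1--96.

\bibitem{JSX}
Z.~Ji, J.~Song, and J.~Xie, \emph{Exceptional maps and abelian points in
backward orbits}, arXiv:2609.24701.

\bibitem{Levin}
G.~M. Levin, \emph{Symmetries on the Julia set},
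Math. Notes \textbf{48} (1990), 1126--1131.

\bibitem{LP}
G.~Levin and F.~Przytycki, \emph{When do two rational functions have the same
Julia set?}, Proc. Amer. Math. Soc. \textbf{125} (1997), 2179--2190.

\bibitem{OW}
M.~Olechnowicz and M.~Weinreich, \emph{Critical loci of self-maps of
projective space}, arXiv:2607.21923.

\bibitem{Pak1}
F.~Pakovich, \emph{On iterates of rational functions with maximal number of
critical values}, J. Anal. Math. \textbf{156} (2025), 213--251.

\bibitem{Pak2}
F.~Pakovich, \emph{Periodic curves for general endomorphisms of
$\mathbb{CP}^1\times\mathbb{CP}^1$}, arXiv:2506.09948.

\bibitem{Stanton}
N.~K. Stanton, \emph{Infinitesimal CR automorphisms of real hypersurfaces},
Amer. J. Math. \textbf{118} (1996), 209--233.

\bibitem{Ueda}
T.~Ueda, \emph{Fatou sets in complex dynamics on projective spaces},
J. Math. Soc. Japan \textbf{46} (1994), 545--555.

\bibitem{Ye}
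H.~Ye, \emph{Rational functions with identical measure of maximal entropy},
Adv. Math. \textbf{268} (2015), 373--395.

\bibitem{YZ1}
X.~Yuan and S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic
line bundles}, Math. Ann. \textbf{367} (2017), 1123--1171.

\bibitem{YZ2}
X.~Yuan and S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic
line bundles II: finitely generated fields}, arXiv:1304.3539.

\bibitem{Z1}
Y.~Zhang, \emph{Measure rigidity for regular polynomial endomorphisms and
applications}, arXiv:2608.23749.

\bibitem{Z2}
Y.~Zhang, \emph{A general endomorphism of $\Pbb^k$ has trivial iterated
centralizer}, arXiv:2609.09858.

\end{thebibliography}
\end{document}
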